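# Loose Hamilton decompositions of dense hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when a dense $k$-uniform hypergraph can be decomposed into Hamilton $\ell$-cycles, where $k-\ell$ does not divide $k$. Our main result shows that, subject to the trivial divisibility constraints, it suffices that a connectivity condition and a Hall-type space condition hold robustly. This is a hypergraph counterpart of the Kühn–Osthus theorem on robust expanders. It follows that any linear minimum codegree forces a decomposition of a regular hypergraph. For hosts that need not be regular, we determine the minimum $d$-degree threshold for decompositions for all such $k$ and $\ell$ and every $d$. For $d\ge\ell$, we also obtain asymptotically optimal packings in every hypergraph above the threshold for Hamiltonicity.

## §1. Introduction

We study when the edges of a dense hypergraph can be partitioned into Hamilton $\ell$-cycles. For graphs, the central result is due to Kühn and Osthus [14]: every large regular robust expander of even linear degree has a Hamilton decomposition. We are not aware of a comparable theorem for $\ell$-cycles in hypergraphs.

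Lang and Sanhueza-Matamala [15] recently showed that if $k-\ell$ does not divide $k$, then robust conditions on connectivity and space guarantee one Hamilton $\ell$-cycle. We prove that conditions of these two kinds also guarantee a full decomposition (Theorem 2.3). The host may have any positive density, and it need not be quasirandom or regular.

### Background

An *$\ell$-cycle* is a $k$-uniform hypergraph (*$k$-graph*) with a cyclic vertex ordering in which the edges are intervals and successive edges share exactly $\ell$ vertices. It is *Hamilton* if it spans the host. We write $\delta_d(G)$ for the least number of edges of $G$ containing a set of $d$ vertices. We call $G$ *regular* if all vertices have the same degree.

Let $\delta_d^{\mathsf{HC}}(k,\ell)$ be the infimum of all $\delta\in[0,1]$ with the following property: for every $\varepsilon>0$ and large $n$ divisible by $k-\ell$, every $n$-vertex $k$-graph with $\delta_d(G)\ge(\delta+\varepsilon)\binom{n-d}{k-d}$ has a Hamilton $\ell$-cycle. For $k-\ell\nmid k$, this threshold was determined for $d=k-1$ by Kühn, Mycroft and Osthus [13] and for $d=k-2$ by Lang and Sanhueza-Matamala [15].

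A *Hamilton $\ell$-decomposition* of $G$ is a partition of its edges into Hamilton $\ell$-cycles. It requires $G$ to be *admissible*, meaning that $k-\ell$ divides $n$ and $n/(k-\ell)$ divides $e(G)$.

Approximate decompositions of pseudorandom hypergraphs were found by Frieze and Krivelevich [8] and by Bal and Frieze [1]. For minimum codegree above $n/2$, large packings were obtained by Ferber, Krivelevich and Sudakov [7] when $\ell<k/2$, and asymptotically optimal ones by Joos, Kühn and Schülke [11] when $\ell=k-1$. The closest exact result concerns perfect matchings. Cheng, Glock and Lane [3] recently extended Baranyai's factorisation theorem [2] to regular $k$-graphs of minimum codegree $(1/2+o(1))n$.

### Outcomes

Our first application shows that the codegree threshold for decomposing regular hypergraphs is zero.

**Theorem 1.1.** *Let $1\le\ell\le k-2$ with $k-\ell\nmid k$, let $\varepsilon>0$, and let $n$ be sufficiently large. An admissible regular $k$-graph $G$ on $n$ vertices has a Hamilton $\ell$-decomposition provided that*

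*(a) $\delta_{\ell+1}(G)\ge\varepsilon n^{k-\ell-1}$, or*

*(b) $\delta_\ell(G)\ge(2^{-(k-\ell)}+\varepsilon)\binom{n-\ell}{k-\ell}$.*

*For odd $\ell$, the constant $2^{-(k-\ell)}$ is best possible.*

For $\ell=1$, this says that every large admissible regular $k$-graph of density at least $2^{1-k}+\varepsilon$ decomposes into loose Hamilton cycles. The corresponding statement for graphs is the Hamilton Decomposition Conjecture of Nash-Williams, proved in exact form for large $n$ by Csaba, Kühn, Lo, Osthus and Treglown [4].

The cycles we consider are not regular. So, unlike in graphs, a minimum degree condition alone can force a decomposition. Define $\delta_d^{\mathsf{HD}}(k,\ell)$ in the same way as $\delta_d^{\mathsf{HC}}(k,\ell)$, but for Hamilton $\ell$-decompositions of admissible $k$-graphs.

**Theorem 1.2.** *Let $1\le\ell\le k-2$ with $k-\ell\nmid k$, and set $a=\lfloor k/(k-\ell)\rfloor$. Then*
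$$
\delta_d^{\mathsf{HD}}(k,\ell)=
\begin{cases}
\max\left\{\dfrac{k}{(a+1)(k-\ell)},\ \dfrac{a(k-\ell)}{k}\right\}&\text{if }\ell\le d\le k-1,\\[2mm]
1&\text{if }1\le d<\ell .
\end{cases}
$$

For instance, the threshold for $\ell=1$ is $3/4$ if $k=3$, and $1-1/k$ if $k\ge4$.

Below this threshold, one can still ask for many edge-disjoint cycles. Let $m^*(G)$ be the largest $m$ for which there are reals $y(e)\in[0,1]$ and $y(e,v)\in[\frac{y(e)}{a+1},\frac{y(e)}{a}]$, for $v\in e\in G$, such that
$$
\sum_{v\in e}y(e,v)=(k-\ell)y(e)\quad\text{for all }e,\qquad \sum_{e\ni v}y(e,v)=m\quad\text{for all }v .
$$
This linear programme bounds the number of edge-disjoint Hamilton $\ell$-cycles. Indeed, set $y(e)=1$ and $y(e,v)=1/\deg_C(v)$ for the edges $e$ of each cycle $C$ in a packing.

**Theorem 1.3.** *Let $1\le\ell\le d\le k-1$ with $k-\ell\nmid k$, let $\varepsilon>0$, and let $n$ be sufficiently large and divisible by $k-\ell$. Every $n$-vertex $k$-graph $G$ with $\delta_d(G)\ge(\delta_d^{\mathsf{HC}}(k,\ell)+\varepsilon)\binom{n-d}{k-d}$ contains at least $(1-\varepsilon)m^*(G)$ edge-disjoint Hamilton $\ell$-cycles.*

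### Organisation of the paper

We state the main result in §2 and deduce Theorems 1.1–1.3 from it in §3. In §4 we reduce the main result to three propositions, which are proved in §§5–7. We close with some questions in §8.

## §2. A framework for Hamilton decompositions

From now on we write
$$
s=k-\ell,\qquad k=as+r,\qquad 0<r<s .
$$
In particular, $s\ge2$ and $s\nmid\ell$. The notation $x\gg y$ means that $y$ is sufficiently small in terms of $x$. Constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$ and $\varepsilon$, unless a subscript indicates otherwise. For a set $X$ of vertices in an $n$-vertex $k$-graph, let $\|X\|=\min\{|X|,n-|X|\}$.

### 2.1. Necessary and sufficient conditions

The *shadow* $\partial_\ell G$ consists of the $\ell$-sets that lie in an edge of $G$. A $k$-graph without isolated vertices is *$\ell$-connected* if any two edges are joined by a sequence of edges in which successive members share at least $\ell$ vertices. Every $\ell$-cycle is $\ell$-connected, so a decomposition treats each component separately. We use the following robust version.

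**Definition 2.1 (Connectivity).** An $n$-vertex $k$-graph $G$ is *$\varepsilon$-inseparable* if, for every partition $\partial_\ell G=\mathcal A\cup\mathcal B$, at least $\varepsilon n^s\min\{|\mathcal A|,|\mathcal B|\}$ edges contain both a member of $\mathcal A$ and a member of $\mathcal B$.

We turn to space. Call a position $i\in[k]$ *heavy* if $i\equiv1,\dots,r\pmod s$, and *light* otherwise. There are $(a+1)r$ heavy positions and $a(s-r)$ light ones. In an edge of an $\ell$-cycle, the vertices in heavy positions have degree $a+1$ and the others have degree $a$.

A *marking* of an edge is a choice of $(a+1)r$ of its vertices. Marked vertices receive a *share* of $1/(a+1)$ and the others a share of $1/a$, so the shares sum to $s$. The least total share that $i$ given vertices can receive is
$$
\phi(i)=\max\left\{\frac{i}{a+1},\ s-\frac{k-i}{a}\right\}.
$$
If we mark the heavy positions in an $\ell$-cycle $C$, then every vertex receives total share $1$. Hence, for every set $X$,
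$$
\sum_{e\in C}\phi(|e\cap X|)\le|V(C)\cap X| .\tag{2.1}
$$
Define the *surplus* of $X$ under an edge weighting $y$ by
$$
\sigma_y(X)=\sum_e y(e)\left(\frac{s|X|}{n}-\phi(|e\cap X|)\right),
$$
and write $\sigma_G$ when every edge of $G$ has weight $1$. By (2.1), a $k$-graph with a Hamilton $\ell$-decomposition satisfies $\sigma_G(X)\ge0$ for all $X$.

**Definition 2.2 (Space).** An $n$-vertex $k$-graph $G$ is *$\varepsilon$-spacious* if $\sigma_G(X)\ge\varepsilon n^{k-1}\|X\|$ for every $X\subseteq V(G)$.

**Theorem 2.3 (Main result).** *For all $1\le\ell\le k-2$ with $k-\ell\nmid k$ and all $\varepsilon>0$, there is $n_0$ such that every admissible, $\varepsilon$-inseparable and $\varepsilon$-spacious $k$-graph on $n\ge n_0$ vertices has a Hamilton $\ell$-decomposition.*

Both conditions survive the deletion of $n$ edges, with $\varepsilon/2$ in place of $\varepsilon$. So if admissibility is weakened to $s\mid n$, we obtain exactly $\lfloor s\,e(G)/n\rfloor$ edge-disjoint Hamilton $\ell$-cycles.

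### 2.2. Methodology

We give each prospective cycle a colour, and aim to cover every edge and every vertex–colour pair exactly once. Keevash and Staden [12] use such an encoding for graphs. We set aside a random reserve and an absorbing set, cover almost everything else with long paths, and finish the cover from the reserve.

As in the refined absorption of Delcourt and Postle [5], each reserved element takes part in boundedly many absorbers. These are arranged along robustly matchable graphs, following Montgomery [16]. The long paths come from random walks and a hypergraph matching theorem, as in [10, 11].

The main difficulty is to build absorbers in a host of small density. Such a host may have no cliques on $k+1$ vertices, and a given edge need not lie in a large complete $k$-partite subgraph. In the spirit of [15], we work in blow-ups of bounded subgraphs, leaving only the prescribed vertices unblown. We show that reordering edges there achieves every change that counting permits (Lemma 5.4). This extends an observation of Kühn, Mycroft and Osthus [13] on paths in complete $k$-partite $k$-graphs.

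## §3. Applications

Let $\operatorname{cr}(X)$ denote the number of edges that meet both $X$ and its complement.

### 3.1. Connectivity

**Lemma 3.1.** *For large $n$, either of the degree conditions (a) and (b) of Theorem 1.1 implies that $G$ is $\Omega(1)$-inseparable.*

*Proof.* Partition the $\ell$-sets into $\mathcal A$ and $\mathcal B$. For an $(\ell-1)$-set $W$, let $A_W=\{x:W\cup\{x\}\in\mathcal A\}$, and define $B_W$ likewise.

Given $S\in\mathcal A$ and $T\in\mathcal B$, turn $S$ into $T$ by exchanging one vertex at a time. Some step leads from $\mathcal A$ to $\mathcal B$. A given step involves $\ell+1$ vertices of $S\cup T$, so it arises from $O(n^{\ell-1})$ pairs $(S,T)$. Therefore
$$
\sum_W|A_W||B_W|=\Omega(n\min\{|\mathcal A|,|\mathcal B|\}).
$$
It remains to show that $\Omega(|A_W||B_W|n^{s-1})$ edges contain $W$ and meet both $A_W$ and $B_W$. Under (a) this is immediate. Under (b), we may assume that $|A_W|\le n/2$. Then, for every $x\in A_W$, the set $W\cup\{x\}$ lies in $\Omega(n^s)$ edges that are not contained in $W\cup A_W$. ∎

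**Lemma 3.2.** *If $G$ is $\varepsilon$-inseparable and $\delta_1(G)\ge\varepsilon n^{k-1}$, then $\operatorname{cr}(X)\ge\varepsilon^2n^{k-1}\|X\|/(2k)$ for every $X$.*

*Proof.* Assume that $|X|\le n/2$, and put $N=\varepsilon n^{k-1}|X|/k$. Let $\mathcal A$ consist of the members of $\partial_\ell G$ inside $X$, and let $\mathcal B$ consist of the others. At least $N$ edges meet the complement of $X$, so $|\mathcal B|n^s\ge N$. Also, at least $N$ edges meet $X$. If half of these leave $X$, we are done. Otherwise $|\mathcal A|n^s\ge N/2$, and inseparability gives $\operatorname{cr}(X)\ge\varepsilon N/2$. ∎

### 3.2. Space

We have $\phi(i)=si/k$ for $i\in\{0,k\}$, and $\phi(i)\le si/k-k^{-2}$ otherwise. Writing $\bar d$ for the average vertex degree, it follows that
$$
\sigma_G(X)\ge\frac sk\sum_{v\in X}(\bar d-\deg v)+\frac{\operatorname{cr}(X)}{k^2}.\tag{3.1}
$$
The sum only changes sign when $X$ is replaced by its complement. So (3.1), Lemma 3.2 and Theorem 2.3 give the following.

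**Corollary 3.3.** *Let $1/k,\varepsilon\gg\eta\gg1/n$. Let $G$ be an admissible $\varepsilon$-inseparable $k$-graph on $n$ vertices whose vertex degrees are at least $\varepsilon n^{k-1}$ and differ by at most $\eta n^{k-1}$. Then $G$ has a Hamilton $\ell$-decomposition.*

Next, let $\theta=\max\{k/((a+1)s),\,as/k\}$. The product of the two terms is at least $1/2$, so $\theta>2/3$.

**Lemma 3.4.** *If $\delta_1(G)\ge(\theta+\varepsilon)\binom{n-1}{k-1}$, then $\sigma_G(X)\ge(\varepsilon s/k)\operatorname{cr}(X)$ for every $X$.*

*Proof.* Set $\gamma=1-\theta-\varepsilon\in[0,1/3]$ and $\gamma'=\gamma/(1-\gamma)\le1/2$. We may assume that $0<|X|<n$. Put $p=|X|/n$, $q=1-p$ and $p'=p-1/n$. For a $k$-set with $i$ vertices in $X$ and $j=k-i$ outside, let $\psi=\min\{\gamma i,\gamma'j\}$. We have
$$
\frac ks\phi(i)=i-\min\left\{\Big(1-\frac{k}{(a+1)s}\Big)i,\ \Big(\frac{k}{as}-1\Big)j\right\},
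$$
and the two coefficients are at least $\gamma+\varepsilon$ and $\gamma'+\varepsilon$, respectively. So it suffices to prove that $\sum_{e\in G}(kp-i+\psi)\ge0$. Since $kp-i$ sums to zero over all $k$-sets, this is equivalent to
$$
\sum_{e\notin G}(pj-qi+\psi)\le\sum_{e\in\binom{V(G)}k}\psi .\tag{3.2}
$$

We first claim that $\psi-qi\le\gamma'pp'j$. This is clear if $q\ge\gamma$. Otherwise,
$$
\psi-qi\le(1-q/\gamma)\psi\le(1-3q)\gamma'j\le pp'\gamma'j,
$$
where the last step uses $q\ge1/n$. The degree condition gives $\sum_{e\notin G}j\le\gamma kq\binom nk$. So the left side of (3.2) is at most $\gamma kpq(1+\gamma'p')\binom nk$.

For the right side, we use
$$
\psi\ge\frac{\gamma ij}{k-1}\left(1+\gamma'\,\frac{i-1}{k-2}\right).
$$
Indeed, for $0<i<k$ the expression on the right is at most $\gamma(1+\gamma')j=\gamma'j$. It is also at most $\gamma i$, because $\frac{j}{k-1}=1-\frac{i-1}{k-1}$ and $\gamma'\le\frac{k-2}{k-1}$. Over all $k$-sets, the averages of $\frac{ij}{k-1}$ and $\frac{i(i-1)j}{(k-1)(k-2)}$ are at least $kpq$ and $kpp'q$, respectively. This proves (3.2). ∎

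### 3.3. Proof of the applications

We recall a construction of Han and Zhao [9]. Split the vertices into halves $X$ and $Y$. Take all $k$-sets with at most $\ell/2$ vertices in $X$, and all $k$-sets with fewer than $\ell/2$ vertices in $Y$. The minimum $\ell$-degree is at least $\binom{n/2-\ell}{s}$.

No $\ell$-set lies in edges of both kinds, so a Hamilton $\ell$-cycle would use only one kind. Counting incidences with the corresponding half gives $an/2\le(n/s)(\ell/2)$, which contradicts $\ell<as$. Hence
$$
\delta_\ell^{\mathsf{HC}}(k,\ell)\ge2^{-s}.\tag{3.3}
$$

*Proof of Theorem 1.1.* The decomposition exists by Lemma 3.1 and Corollary 3.3. For odd $\ell$, the construction above is regular. If $2ks\mid n$, it can be made admissible by deleting fewer than $k$ edge-disjoint perfect matchings. ∎

*Proof of Theorem 1.2.* For $d\ge\ell$, the upper bound follows from Lemmata 3.1, 3.2 and 3.4 and Theorem 2.3. Here we use that relative minimum degrees do not decrease when $d$ decreases.

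In the following constructions, we take $s\mid n$ and achieve admissibility by deleting fewer than $n$ edges, at most $\sqrt n$ at each vertex.

A decomposition into $m=s\,e(G)/n$ cycles requires every vertex degree to lie between $am$ and $(a+1)m$. The upper bound fails in a random $k$-graph of fixed density below $k/((a+1)s)$, after adding all edges through one vertex. The lower bound fails in the complete $k$-graph, after keeping each edge through one vertex only with a fixed probability below $as/k$. In both cases, the relative minimum codegree is asymptotically at least the chosen constant. Thus $\delta_d^{\mathsf{HD}}(k,\ell)\ge\theta$.

If $d<\ell$, fix an edge $e$ of the complete $k$-graph and delete all other edges that share at least $\ell$ vertices with $e$. Every $d$-set loses $O(n^{k-d-1})$ edges, and $e$ lies in no $\ell$-cycle. ∎

*Proof of Theorem 1.3.* By Lemma 3.1 and (3.3), $G$ is $\Omega(1)$-inseparable. We first find a bounded positive weighting with large surplus. Let $1/k,\varepsilon\gg\xi\gg\zeta\gg1/q\gg1/n$ with $s\mid q$. Sample $q$ vertices independently from the distribution
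$$
\pi(v)=\frac1n\left(1+\xi\,\frac{\bar d-\deg v}{n^{k-1}}\right).
$$
With probability at least $1-\zeta$, the samples are distinct and induce a $k$-graph of relative minimum $d$-degree at least $\delta_d^{\mathsf{HC}}(k,\ell)+\varepsilon/2$. This follows from McDiarmid's inequality, and it remains true conditional on the value of any one sample. In this event, choose an $\ell$-cycle $C$ spanning the samples. Otherwise, let $C$ be empty.

Let $y_1(e)=\Pr[e\in C]\le(2q/n)^k$. The probability that $v\in V(C)$ lies between $(1-\zeta)q\pi(v)$ and $q\pi(v)$. So (2.1) gives
$$
\sigma_{y_1}(X)\ge-\frac{q\xi}{n^k}\sum_{v\in X}(\bar d-\deg v)-\frac{2\zeta q}{n}\|X\| .
$$
Set $y_0=1+\frac{sn^k}{kq\xi}y_1$ on the edges of $G$. Then $1\le y_0\le M:=1+(2q)^k/\xi$. By (3.1) and Lemma 3.2, we have $\sigma_{y_0}(X)=\Omega(n^{k-1}\|X\|)$.

Let $y^*$ attain $m^*(G)$, and note that $\sigma_{y^*}\ge0$. Form $G'\subseteq G$ by keeping each edge $e$ independently with probability
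$$
y(e)=(1-\varepsilon/2)y^*(e)+\frac{\varepsilon}{2M}\,y_0(e).
$$
The squares of the coefficients in $\sigma_{G'}(X)$ sum to $O(n^{k-1}\|X\|)$. By Hoeffding's inequality, $\sigma_{G'}(X)<\sigma_y(X)/2$ therefore has probability $\exp(-\Omega_M(n^{k-1}\|X\|))$. Similarly, a partition of the $\ell$-sets whose smaller class has size $j$ keeps $\Omega_M(jn^s)$ crossing edges, except with probability $\exp(-\Omega_M(jn^s))$.

By a union bound, with high probability $G'$ is $\Omega_M(1)$-spacious and $\Omega_M(1)$-inseparable, and $\lfloor s\,e(G')/n\rfloor\ge(1-\varepsilon)m^*(G)$. We conclude by Theorem 2.3 and the remark after it. ∎

## §4. Proof of the main result

For the rest of the paper, let $G$ satisfy the assumptions of Theorem 2.3. Set $V=V(G)$ and $m=s\,e(G)/n$. Applying Definitions 2.1 and 2.2 to singletons and their complements gives
$$
\varepsilon n^{k-1}\le m\le n^{k-1},\qquad\delta_1(G)\ge m,\qquad\deg(S)\ge\varepsilon n^s\ \text{ for all }S\in\partial_\ell G.\tag{4.1}
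$$

### 4.1. Preprocessing

A *tuple* of a $k$-graph is an ordering of a member of its shadow. An *arc* is an ordering $(v_1,\dots,v_k)$ of an edge. Its *tail* is $(v_1,\dots,v_\ell)$, its *head* is $(v_{s+1},\dots,v_k)$ and its *front* is the set $\{v_{\ell+1},\dots,v_k\}$.

A *walk* is a sequence of arcs in which each head is the next tail. It runs *from* its first tail *to* its last head, and these are its *end tuples*. It is a *path* if the first tail and all the fronts are pairwise disjoint. The vertices of a path outside its end tuples are called *inner*.

We call the members of $[m]$ *colours* and the members of $V\times[m]$ *spots*. An *element* is an edge of $G$ or a spot. A path $P$ of colour $c$ *uses* its edges and the spots in $V(P)\times\{c\}$. A *system* is a set of coloured paths that use pairwise disjoint sets of elements. It *covers* the union of these sets, and its *ends* are the triples (colour, first tuple, last tuple) of its paths.

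For a set $F$ of elements, let $\operatorname{disc}(F)$ be its number of spots minus $s$ times its number of edges. We say that $F$ is

- *balanced* if $\operatorname{disc}(F)=0$ and its number of spots of each colour is divisible by $s$;
- *$\beta$-bounded* if every $\ell$-set lies in at most $\beta n^s$ of its edges, every vertex lies in at most $\beta n^{k-1}$ of its spots, and every colour lies in at most $\beta n$ of its spots.

The set of all elements is balanced, since $G$ is admissible.

### 4.2. Embedding small structures

All greedy steps of the proof have the following form.

**Definition 4.1 (Task).** A *$C$-task* consists of a random set $\Xi$ of at most $C$ elements and a set of at most $C$ *anchors*. Each anchor is an $\ell$-set, a vertex or a colour. A vertex or colour is *anchored* if it is, or lies in, an anchor. We require the following.

(T1) Every edge $f$ satisfies $\Pr[f\in\Xi]\le Cn^{j-k}$, where $j\ge0$ is the largest number of vertices that $f$ shares with one anchor.

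(T2) The probability that a spot $(v,c)$ lies in $\Xi$ is at most $C/(nm)$ if neither $v$ nor $c$ is anchored, at most $C/m$ if only $v$ is, at most $C/n$ if only $c$ is, and zero if both are.

A list of tasks is *$\eta$-sparse* if it has at most $\eta n^k$ members, and every $\ell$-set, vertex and colour is an anchor of at most $\eta n^s$, $\eta n^{k-1}$ and $\eta n$ of them, respectively.

**Lemma 4.2.** *Let $1/k,\varepsilon,1/C\gg\beta\ge\eta\gg1/n$, and let $F$ be $\beta$-bounded. The members of any $\eta$-sparse list of $C$-tasks have pairwise disjoint outcomes whose union avoids $F$ and is $O(C\eta)$-bounded.*

*Proof.* For $0\le j\le\ell$, every $j$-set lies in at most $\beta'n^{k-j}$ edges of a $\beta'$-bounded set. So by (T1), (T2) and (4.1), each $\Xi$ meets a given $\beta'$-bounded set with probability $O(C^2\beta')$. Similarly, $O(\eta n^{k-j})$ tasks have an anchor containing a given $j$-set. Hence there is $K=O(1)$ such that, for every element $x$, the sum of $\Pr[x\in\Xi]$ over the list is at most $KC\eta$.

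Process the tasks in turn. Sample each $\Xi$ conditional on avoiding $F$ and the earlier outcomes. Stop if the union of the outcomes ceases to be $4KC\eta$-bounded. Until then, the conditioning at most doubles probabilities.

Each boundedness constraint concerns a set of at most $b$ elements, where $b\in\{n^s,n^{k-1},n\}$. In each step, at most $C$ of these elements are chosen, and the conditional expectations of these numbers sum to at most $2KC\eta b$. By Freedman's inequality, the total exceeds $4KC\eta b$ with probability at most $\exp(-\Omega(\eta n))$. A union bound finishes the proof. ∎

A *bundle* is a set of $s$ spots of one colour. A *unit* consists of one edge and one bundle. An *absorber* for a unit $Z$ is a set $A$ of elements, disjoint from $Z$, such that $A$ and $A\cup Z$ are covered by two systems with the same ends. The next result is proved in §5.

**Proposition 4.3 (Allocation).** *There is $C=O(1)$ with the following properties.*

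*(a) For every colour $c$ and all disjoint tuples $S,T$ of $G$, there is a $C$-task with anchors $S$, $T$ and $c$, each of whose outcomes consists of the edges and inner spots of a path of colour $c$ from $S$ to $T$.*

*(b) For every unit $Z=\{e\}\cup(D\times\{c\})$, there is a $C$-task whose outcomes are absorbers for $Z$. Its anchors are $c$, the vertices of $e\cup D$ and two $\ell$-subsets of $e$.*

### 4.3. Absorbing and covering

The following two results are proved in §6 and §7.

**Proposition 4.4 (Absorbing set).** *Let $1/k,\varepsilon\gg p\gg\eta\gg1/n$, and let $\Gamma$ be a $2p$-bounded set. Then there are an $O(p)$-bounded set $A$ disjoint from $\Gamma$ and tuples $S_c,T_c$ for $c\in[m]$ such that*

*(a) every $\ell$-set underlies $O(\eta n^s)$ of these tuples, and*

*(b) for every balanced $L\subseteq\Gamma$, the set $A\cup L$ is covered by a system with exactly one path of each colour $c$, which runs from $S_c$ to $T_c$.*

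**Proposition 4.5 (Almost cover).** *Let $1/k,\varepsilon\gg\beta\gg\eta\gg1/n$. Let $F$ be $\beta$-bounded with $|\operatorname{disc}(F)|\le kn^{k-1}$. Then there is a system avoiding $F$ such that*

*(a) the uncovered elements outside $F$ form an $\eta$-bounded set, and*

*(b) every colour has at most $\eta n$ paths, and every $\ell$-set underlies at most $\eta n^s$ end tuples.*

### 4.4. Putting everything together

*Proof of Theorem 2.3.* Let $1/k,\varepsilon\gg p\gg\eta\gg1/n$. We use three kinds of tasks.

1. For an edge $e$, take $e\times\{c\}$ for a uniformly random colour $c$. The anchors are the vertices of $e$.
2. For a spot $(v,c)$, take a uniformly random edge $f\ni v$ together with $(f\setminus\{v\})\times\{c\}$. The anchors are $v$ and $c$.
3. The connecting tasks of Proposition 4.3(a).

These are polynomially many $C$-tasks, for some $C=O(1)$.

Form a reserve $\Gamma$ by including each element independently with probability $p$. For each task, $\Pr_\Xi[\Xi\subseteq\Gamma]$ has expectation at least $p^C$. An element $x$ affects this quantity by at most $\Pr[x\in\Xi]$, and the squares of these bounds sum to at most $C^2/n$. By the inequalities of McDiarmid and Chernoff, we can fix a $2p$-bounded set $\Gamma$ with $|\operatorname{disc}(\Gamma)|\le n^{k-1}$ such that $\Pr[\Xi\subseteq\Gamma]\ge p^C/2$ for every task. We now condition each task on $\Xi\subseteq\Gamma$. This gives $C'$-tasks with $C'=2Cp^{-C}$.

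Apply Proposition 4.4 to obtain $A$, and let $\mathcal P_0$ be its system for $L=\varnothing$. Since $\mathcal P_0$ has $m$ paths, we have $\operatorname{disc}(A)=\ell m$. So Proposition 4.5 applies to $F=A\cup\Gamma$ and yields a system $\mathcal P_1$.

For every element outside $F$ that $\mathcal P_1$ does not cover, take the corresponding task of the first or second kind. This list is $O(\eta)$-sparse. By Lemma 4.2, we obtain a system $\mathcal P_2$ of one-edge paths that covers these elements together with an $O(C'\eta)$-bounded subset of $\Gamma$.

In each colour, arrange the paths of $\mathcal P_0\cup\mathcal P_1\cup\mathcal P_2$ cyclically. There are at least two of them. The tasks that connect consecutive paths form an $O(C'\eta)$-sparse list. By Lemma 4.2, they have disjoint outcomes within the unused part of $\Gamma$.

Each colour now carries a single $\ell$-cycle. These cycles use every element exactly once, apart from a set $L\subseteq\Gamma$. The elements used by a coloured cycle form a balanced set, and so does the set of all elements. Hence $L$ is balanced. Replace $\mathcal P_0$ by the system that covers $A\cup L$, which has the same ends. Every spot is now used, so all $m$ cycles are Hamilton. They partition the edges of $G$. ∎

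## §5. Allocation

In this section we prove Proposition 4.3. We first find a suitable blow-up that has many copies in $G$, and then build the required structures inside it.

### 5.1. Scaffolds

A $k$-graph $H$ is *rooted at* $R\subseteq V$ if $V(H)\cap V=R$. A *copy* of $H$ is an injection $V(H)\to V$ that fixes every root and maps edges to edges of $G$. We call $H$ *abundant* if it has $O(1)$ vertices and $\Omega(n^{v(H)-|R|})$ copies.

**Lemma 5.1.** *For all $S,S'\in\partial_\ell G$, there is an abundant $\ell$-connected $k$-graph rooted at $S\cup S'$ whose shadow contains $S$ and $S'$.*

*Proof.* A *chain of length $j$* is a sequence $S=T_0,e_1,T_1,\dots,e_j,T_j$ of $\ell$-sets and edges with $T_{i-1}\cup T_i\subseteq e_i$. It spans at most $js$ vertices outside $S$. Say that $T$ is *$(j,\gamma)$-reached* if at least $\gamma n^{js-\ell}$ such chains end in $T$.

By (4.1), there are $\Omega(n^{\ell s})$ chains of length $\ell$ whose last set avoids $S$, since we can discard one vertex of $S$ in each step. At most $O(n^{\ell s-\ell})$ of them end in any given set. So at least $\alpha n^\ell$ sets are $(\ell,\alpha)$-reached, for some $\alpha=\Omega(1)$.

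Suppose that the family $\mathcal A$ of $(j,\gamma)$-reached sets satisfies $\alpha n^\ell\le|\mathcal A|\le\frac23|\partial_\ell G|$. By inseparability, at least $\varepsilon\alpha n^k/2$ edges contain $\ell$-sets both inside and outside $\mathcal A$. So at least $\varepsilon\alpha n^\ell/4$ sets outside $\mathcal A$ each lie in at least $\varepsilon\alpha n^s/4$ of these edges. These sets are $(j+1,\gamma\varepsilon\alpha/4)$-reached, and by (4.1) so are the members of $\mathcal A$. Iterating, we find $j=O(1)$ such that more than two thirds of $\partial_\ell G$ is $(j,\Omega(1))$-reached.

The same holds for $S'$, with some $j'$. Hence there are $\Omega(n^{(j+j')s-\ell})$ pairs of chains from $S$ and $S'$ that end in a common set disjoint from $S\cup S'$. The edges of such a pair form an $\ell$-connected $k$-graph with at most $(j+j')s-\ell$ vertices outside $S\cup S'$. Its most frequent rooted isomorphism type is abundant. ∎

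**Definition 5.2 (Scaffold).** Let $\mathcal S$ be a family of $\ell$-subsets of $R$. A $k$-graph $H$ rooted at $R$ is a *scaffold for $(R,\mathcal S)$* if the following hold.

(S1) We have $\mathcal S\subseteq\partial_\ell H$, and every root is the only root of some edge. If an edge has several roots, then they lie in a common member of $\mathcal S$.

(S2) Every $S\in\partial_\ell H$ lies in an edge with no roots outside $S$.

(S3) The $k$-graph $H-R$ is $\ell$-connected.

**Lemma 5.3.** *If $1\le|R|=O(1)$ and $\mathcal S\subseteq\partial_\ell G$, then there is an abundant scaffold for $(R,\mathcal S)$.*

*Proof.* By (4.1), abundance is preserved when we use additional vertices to extend a root, a member of $\mathcal S$ or a member of the current shadow to an edge. Do this first for every root and every member of $\mathcal S$. This gives (S1).

Next, for $i=\ell,\dots,0$, extend every member of the current shadow that has exactly $i$ roots. Every $\ell$-subset of an edge added in this round either satisfies (S2) or has fewer than $i$ roots. So (S2) holds at the end, and (S1) is preserved. By applying (S2) repeatedly and discarding a root each time, we see that every non-root vertex lies in an edge of $H-R$.

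Finally, suppose that $S$ and $S'$ lie in the shadows of different components of $H-R$. For each copy of $H$, apply Lemma 5.1 to the images of $S$ and $S'$. A constant proportion of the copies yield the same rooted isomorphism type. Gluing this type to $H$ preserves abundance, adds only root-free edges and reduces the number of components. After $O(1)$ such steps, (S3) holds. ∎

For a scaffold $H$, obtain $H^\infty$ by replacing each non-root vertex with an infinite *cluster* of *clones*. The edges of $H^\infty$ are the $k$-sets that project bijectively onto edges of $H$.

If $H$ is abundant, then so is every subgraph of $H^\infty$ that contains $R$ and has $O(1)$ vertices. This is the usual supersaturation argument. The copies of $H$ form a subset of $V^h$ of positive density, where $h=v(H)-|R|$. By Hölder's inequality, this subset contains $\Omega_t(n^{ht})$ products of $h$ disjoint $t$-sets.

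### 5.2. Lattice completeness

Fix a scaffold $H$. We work in the free abelian group generated by the tuples and the vertices of $H^\infty$. These are regarded as different generators even when $\ell=1$. For an arc $g$ with tail $S$, head $T$ and front $U$, set
$$
b(g)=T-S+\sum_{u\in U}u .
$$
An *orientation* of a finite edge set selects one arc for each edge. We extend $b$ to orientations by summing.

A vector $y$ is *flexible* if, for every finite set $F$ of edges, there is a finite edge set $B\subseteq H^\infty\setminus F$ with orientations $B_0,B_1$ such that $b(B_1)-b(B_0)=y$. The flexible vectors form a group, since their witnesses can be chosen to be disjoint.

**Lemma 5.4.** *A vector is flexible whenever its tuple coefficients sum to zero and its vertex coefficients sum to zero.*

*Proof.* Write $y\equiv y'$ if $y-y'$ is flexible. We must show that any two tuples are equivalent and that any two vertices are equivalent. The definition gives the following rule.

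($*$) If infinitely many edges have orderings $g,g'$ with $y\equiv b(g')-b(g)$, then $y\equiv0$.

Let $\tau_i$ exchange the entries in positions $i$ and $i+1$. We first show that $S\equiv\tau_iS$ for all tuples $S$ and all $1\le i<\ell$. By (S2), every tuple lies in infinitely many edges.

For $s\nmid i$, we use upward induction on $i$. Compare an arc $g$ that has tail $S$ with $\tau_ig$. Their fronts agree. Their heads agree if $i<s$, and they differ by $\tau_{i-s}$ if $i>s$. So ($*$) gives $S\equiv\tau_iS$.

For $s\mid i$, we use downward induction on $i$. Compare an arc $g$ that has head $S$ with $\tau_{i+s}g$. Since $s\nmid\ell$, we have $i+s\ne\ell$, so their fronts agree. Their tails agree if $i+s>\ell$, and they differ by $\tau_{i+s}$ if $i+s<\ell$. Again ($*$) applies. Thus all orderings of a set in the shadow are equivalent.

Now suppose that $W\cup\{u,v\}$ is an $(\ell+1)$-set that lies in infinitely many edges, where $|W|=\ell-1$. Order such an edge so that it ends with $v,u,W$, and apply $\tau_s$. Since $s\ne\ell$, neither the front nor the set underlying the tail changes. So ($*$) gives $(u,W)\equiv(v,W)$.

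Next, order the edge so that it begins with $W,u,v$, and apply $\tau_\ell$. The set underlying the head does not change, and the two tails are equivalent by the previous paragraph. In the front, $v$ is replaced by $u$. So ($*$) gives $u\equiv v$.

Since $s\ge2$, this applies to every $(\ell+1)$-subset of a root-free edge. By (S2) and (S3), all root-free tuples are equivalent, and so are all non-root vertices.

Finally, suppose that a tuple $S$ contains a root $u$. Take an edge $S\cup U$ as in (S2), and let $v\in U$. The set $S\cup\{v\}$ lies in infinitely many edges. So $u\equiv v$, and $S$ is equivalent to a tuple with fewer roots. Induction completes the proof. ∎

The *visit vector* of a walk records how many of its fronts contain each vertex.

**Corollary 5.5.** *Any two tuples of $H-R$ are joined by a walk in $H-R$. Moreover, let $S$ be a tuple of $H-R$, and let $z\in\mathbb Z^{V(H-R)}$ have coordinate sum divisible by $s$. Then $H-R$ has two walks from $S$ to $S$ whose visit vectors differ by $z$.*

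*Proof.* Consider the digraph on the tuples of $H-R$ in which each arc leads from its tail to its head. Every tuple has equal indegree and outdegree.

Apply Lemma 5.4 to the rootless scaffold $H-R$ and project. This shows that every difference of two tuples is an integer combination of vectors $b(g)$. So the digraph is weakly connected, and therefore strongly connected.

If the coordinates of $z$ sum to $js$, then $z-j\,b(g)$ lifts to a flexible vector for any arc $g$. Hence $z=\sum_g x_g\,b(g)$ for some integers $x_g$. Since $z$ has no tuple part, these integers form a circulation. For large $N$, the multiplicities $N$ and $N+x_g$ both define connected Eulerian multidigraphs. Their Euler tours are the desired walks. ∎

### 5.3. Paths and switches

In the following constructions, a *new* vertex is a non-root vertex of $H^\infty$ that has not been used before. Only finitely many vertices are ever in use, so every cluster always has new vertices.

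**Lemma 5.6.** *Let $S,T$ be disjoint tuples of $H^\infty$, and let $D$ be a finite vertex set disjoint from both. Then there is a path from $S$ to $T$ that contains $D$, whose other inner vertices are new, and each of whose edges contains a new inner vertex.*

*Proof.* Suppose first that $D=\varnothing$, and project $S$ and $T$ to $H$. By (S2), we can walk forwards from $S$ and backwards from $T$, adding only non-root vertices, until we reach root-free tuples. Join these by a walk in $H-R$ with at least $k$ arcs, using Corollary 5.5. Now lift every inner position to its own new clone.

In general, place each vertex of $D$ in an arc whose other vertices are new. Then join $S$, these arcs and $T$ in succession. ∎

**Lemma 5.7 (Switch).** *Let $D,D'$ be disjoint finite vertex sets of $H^\infty$ with $|D|\equiv|D'|\pmod s$. Then there are a set $W$ of new vertices and families $\mathcal P,\mathcal P'$, each consisting of vertex-disjoint paths, such that*

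*(a) $V(\mathcal P)=W\cup D$ and $V(\mathcal P')=W\cup D'$,*

*(b) $\mathcal P$ and $\mathcal P'$ have the same ordered pairs of end tuples, and*

*(c) $\mathcal P$ and $\mathcal P'$ are edge-disjoint, and all their edges meet $W$.*

*Proof.* Suppose first that $D=\{x\}$ and $D'=\{x'\}$ for clones $x,x'$ of one vertex. Take an edge of $H-R$ with clusters $V_1,\dots,V_k$ such that $x,x'\in V_k$. Let $P$ be the path with vertex sequence $u_1,\dots,u_{2sk+\ell}$, where $u_i\in V_i$ with cluster indices modulo $k$. Here $u_k=x$ and all other vertices are new.

Obtain $P'$ by shifting the vertices $u_k,u_{2k},\dots,u_{2sk}$ cyclically by two places among their positions, and then replacing $x$ with $x'$. The end tuples do not change. Since $2s\ge4$, every shifted vertex moves by at least $2k$ positions. So every edge of $P'$ contains either $x'$ or two vertices that are at least $k$ positions apart in $P$. Hence $P$ and $P'$ are edge-disjoint.

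In general, choose disjoint tuples $S,T$ of new vertices. By Lemma 5.6, there are paths $P$ and $P'$ from $S$ to $T$ through $D$ and $D'$, respectively, with disjoint sets of new inner vertices. The sizes of these two sets are congruent modulo $s$.

By Corollary 5.5, we can insert closed walks directly after $S$, lifted to new vertices, so that $P$ and $P'$ have equally many new inner vertices in every cluster. Pair each new inner vertex $x$ of $P$ with a clone $x'$ among those of $P'$. For each pair, the first case gives paths $Q_x\ni x'$ and $Q_x'\ni x$ whose other vertices are common and new. Let $\mathcal P$ consist of $P$ and the paths $Q_x$, and let $\mathcal P'$ consist of $P'$ and the paths $Q'_x$. ∎

### 5.4. Absorbers

Let $Z=\{e\}\cup(D\times\{c\})$ be a unit, and fix an ordering $\vec e$ of $e$. Let $H$ be a scaffold for $(e\cup D,\mathcal S)$, where $\mathcal S$ consists of the sets underlying the tail and the head of $\vec e$. Note that $e\notin H^\infty$ by (S1). In addition to $c$, we allow an unlimited supply of *auxiliary* colours.

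**Lemma 5.8.** *The unit $Z$ has a finite absorber that consists of edges of $H^\infty$ and of spots that have a non-root vertex or an auxiliary colour.*

*Proof.* We construct the two systems in three steps.

*Step 1: orientations.* By Lemma 5.4, the vector $\sum_{v\in D}v-b(\vec e)$ is flexible. So there are a finite edge set $B\subseteq H^\infty$, an orientation $B_0$ of $B$ and an orientation $B_1$ of $B\cup\{e\}$ such that
$$
b(B_1)-b(B_0)=\sum_{v\in D}v .\tag{5.1}
$$
For each arc of $B_0$, take a path from its head to a new tuple, and another from there to its tail (Lemma 5.6). Add the arcs of these paths to both orientations, and their edges to $B$.

This preserves (5.1) and makes the tuple part of $b(B_0)$ vanish. Hence the tuple part of $b(B_1)$ vanishes as well. So there is a permutation $\pi$ of the disjoint union $B_0\sqcup B_1$ that preserves both parts and for which the head of each $g$ is the tail of $\pi(g)$.

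*Step 2: edges.* Choose disjoint new tuples $S^*,T^*$. For each $g\in B_0\sqcup B_1$, take a private auxiliary colour $c_g$. By Lemma 5.6, take a path $P_g$ from $S^*$ to the tail of $g$ and a path $Q_g$ from the tail of $g$ to $T^*$. For $i\in\{0,1\}$, define a system $\mathcal Q_i$ whose path of colour $c_g$ is
$$
P_g\,g\,Q_{\pi(g)}\quad\text{if }g\in B_i,\qquad\qquad P_g\,Q_g\quad\text{otherwise}.
$$
The two systems have the same ends. They use the same edges, except that $\mathcal Q_1$ also uses $e$.

Let $N_i$ be the set of spots used by $\mathcal Q_i$. A path consists of its first tuple and the fronts of its arcs. So by (5.1), the vertices of $D$ occur once more often in $N_1$ than in $N_0$, and all other vertices occur equally often. Each colour $c_g$ occurs $\ell$ times modulo $s$ in both sets.

*Step 3: spots.* Set
$$
M_0=N_1\setminus N_0,\qquad M_1=(N_0\setminus N_1)\cup(D\times\{c\}).
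$$
It suffices to extend each $\mathcal Q_i$, keeping the ends equal, so that it additionally covers $M_i$ and a set that does not depend on $i$.

Every vertex occurs equally often in $M_0$ and $M_1$. So we can write $M_0=\{(v_j,c_j):j\in J\}$ and $M_1=\{(v_j,c_j'):j\in J\}$, where $c_j\ne c'_j$. Moreover, every colour occurs equally often in the two sets modulo $s$.

To *exchange $(D_0,D_1)$ between the colours $x$ and $x'$*, apply Lemma 5.7 to $D_0$ and $D_1$ to obtain $\mathcal P$ and $\mathcal P'$. Add $\mathcal P$ in colour $x$ and $\mathcal P'$ in colour $x'$ to $\mathcal Q_0$. Add both families to $\mathcal Q_1$ with the colours reversed. The ends of the two systems remain equal. Apart from a common set of previously unused elements,

- $\mathcal Q_0$ gains $(D_0\times\{x\})\cup(D_1\times\{x'\})$, and
- $\mathcal Q_1$ gains $(D_0\times\{x'\})\cup(D_1\times\{x\})$.

Choose distinct new vertices $z_j$ for $j\in J$, and a further auxiliary colour $c^*$. For every $j$, exchange $(\{v_j\},\{z_j\})$ between $c_j$ and $c_j'$. Then, for every colour $x$ occurring in $M_0\cup M_1$, exchange
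$$
\big(\{z_j:c_j=x\},\ \{z_j:c_j'=x\}\big)
$$
between $x$ and $c^*$. This is possible because the two sets are disjoint and their sizes are congruent modulo $s$.

Now $\mathcal Q_i$ has gained $M_i$. In both systems, each of the spots $(z_j,c_j)$, $(z_j,c_j')$ and $(z_j,c^*)$ is used exactly once. So the set covered by $\mathcal Q_0$ is an absorber for $Z$. Finally, $\mathcal Q_0$ uses the colour $c$ only on non-root vertices, because every $c_j$ is auxiliary. ∎

*Proof of Proposition 4.3.* For (a), take an abundant scaffold for $(S\cup T,\{S,T\})$ and a path from Lemma 5.6. For (b), take an abundant scaffold as above and an absorber from Lemma 5.8. There are only $O(1)$ isomorphism types of scaffolds with their root data. So in both cases the structure has size $O(1)$, and its underlying subgraph of $H^\infty$ is abundant.

Choose a uniformly random copy of this subgraph. Independently, choose a uniformly random injection of the auxiliary colours into $[m]\setminus\{c\}$. Any $j$ non-root vertices take prescribed values with probability $O(n^{-j})$. An auxiliary colour takes a prescribed value with probability $O(1/m)$. So (T1) follows from (S1). Condition (T2) holds because none of the spots in question combines a root with $c$. ∎

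## §6. The absorbing set

A *pool* is a bipartite graph with classes $I\cup I'$ and $J\cup J'$ that has the following property: for all $I_0\subseteq I$ and $J_0\subseteq J$ of equal size, the subgraph induced on $I_0\cup I'\cup J_0\cup J'$ has a perfect matching.

**Lemma 6.1.** *For all disjoint finite sets $I$ and $J$, there is a pool with maximum degree $O(1)$ and $|I'|=|J'|=O(|I|+|J|)$.*

*Proof.* Deleting vertices of $I$ or $J$ from a pool leaves a pool, so we may assume that $|I|=|J|=N$. Pippenger [18] constructed an acyclic digraph of bounded degree on $O(N)$ vertices, with sources $I$ and sinks $J$, in which any equally large sets of sources and sinks are joined by vertex-disjoint paths.

Split every other vertex $x$ into $x^+\in I'$ and $x^-\in J'$, and join these two vertices. Write $x^+=x$ for sources and $x^-=x$ for sinks. Replace each directed edge $xy$ by the edge $x^+y^-$. Disjoint paths from $I_0$ to $J_0$, together with the edges $x^+x^-$ at the unused inner vertices, give the required matching. ∎

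*Proof of Proposition 4.4.* We first construct an $O(p)$-bounded set $Y$ disjoint from $\Gamma$ and a family $\mathcal Z$ of units in $\Gamma\cup Y$ such that

(i) every element lies in $O(1)$ members of $\mathcal Z$, and

(ii) for every balanced $L\subseteq\Gamma$, some members of $\mathcal Z$ partition $L\cup Y$.

The set $Y$ consists of the elements called *extra* below. We treat these as distinct symbols at first, and place them afterwards.

Fix a colour $c$. Take a pool in which $I$ is the set of spots of colour $c$ in $\Gamma$ and $|J|=s\lceil|I|/s\rceil$. Represent each vertex of $I'$ by one extra spot of colour $c$, and each vertex of $J\cup J'$ by $s-1$ such spots. Every edge of the pool then defines a bundle. In addition, split $J$ into groups of size $s$, and split the spots of each group into $s-1$ bundles. Let $Y_c$ be the set of extra spots used here.

For every $L_c\subseteq I$ of size divisible by $s$, some of these bundles partition $L_c\cup Y_c$. Indeed, apply the pool property with $I_0=L_c$ and with $J_0$ a union of $|L_c|/s$ groups, and cover the other groups by their own bundles. In particular, $s$ divides $|Y_c|$.

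Next, take a single further pool. Its set $I$ consists of all the bundles defined so far. Its set $J$ consists of the edges of $\Gamma$ and a set $E_0$ of $\sum_c|Y_c|/s$ extra edges. Represent the vertices of $I'$ by disjoint extra bundles and those of $J'$ by extra edges. Every edge of this pool defines a unit, and we let $\mathcal Z$ be the family of these units. Then (i) holds.

For (ii), partition the spots of $L$ together with $\bigcup_cY_c$ into bundles as above. Since $\operatorname{disc}(L)=0$, the number of these bundles equals the number of edges in $L\cup E_0$. So the pool property gives (ii).

We have introduced $O(pn)$ extra spots of each prescribed colour, and $O(pn^k)$ further extra bundles and edges. Choosing each of them uniformly at random defines an $O(p)$-sparse list of $O(1)$-tasks. Lemma 4.2 places them disjointly outside $\Gamma$, in such a way that $Y$ is $O(p)$-bounded.

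By (i), the tasks of Proposition 4.3(b) for the units in $\mathcal Z$ form an $O(p)$-sparse list. Lemma 4.2 gives pairwise disjoint absorbers $A_Z$ that avoid $\Gamma\cup Y$ and have an $O(p)$-bounded union.

A further application gives two more one-edge paths in each colour, disjoint from everything so far. The relevant list has only two tasks per colour and is $\eta$-sparse. So these paths use an $O(\eta)$-bounded set.

In each colour $c$, list the paths of the systems covering the sets $A_Z$, and put the two additional paths first and last. Let $S_c$ and $T_c$ be the first and last tuple of this sequence. Then (a) holds. The tasks that connect consecutive paths form an $O(p)$-sparse list, so Lemma 4.2 provides connections that avoid $\Gamma$ and all earlier choices. Let $A$ be the union of $Y$, the absorbers, the additional paths and the connections.

Given a balanced set $L\subseteq\Gamma$, partition $L\cup Y$ as in (ii). For each unit $Z$ in this partition, use the system that covers $A_Z\cup Z$. For every other unit, use the system that covers $A_Z$. The ends do not depend on these choices, so the connections join the paths as required in (b). ∎

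## §7. Covering almost everything

We use the following special case of a theorem of Ehard, Glock and Joos [6], in the weighted form of [11, Corollary 3.6]. Parallel edges may be allowed, by adding a private vertex to each edge.

**Theorem 7.1.** *Let $1/h,1/K,\xi\gg1/n$. Let $\mathcal H$ be an $h$-graph with at most $n^K$ edges and with edge weights $\omega\ge n^{-K}$. Suppose that the edges at any vertex have total weight at most $1$, and that those at any pair of vertices have total weight at most $n^{-1/2}$. Let $\mathcal E$ be a family of at most $n^K$ edge sets, each of weight at least $n^{1/2}$. Then $\mathcal H$ has a matching $M$ with $|M\cap E|=(1\pm\xi)\omega(E)$ for every $E\in\mathcal E$.*

Given edge weights $y$ and a random marking of each edge, the *load* of a vertex $v$ is the sum, over all $e\ni v$, of $y(e)$ times the expected share of $v$ in $e$.

**Lemma 7.2.** *Let $y\ge0$ be an edge weighting of a $k$-graph, and let $w$ be a vertex weighting of total weight $s\sum_ey(e)$. Suppose that $\sum_ey(e)\phi(|e\cap X|)\le w(X)$ for every vertex set $X$. Then there are random markings with load vector $w$.*

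*Proof.* The attainable load vectors form a compact convex set. If $w$ is not attainable, then some vector $z$ satisfies $\langle z,w\rangle<\langle z,w'\rangle$ for every attainable $w'$. Since $w$ and all these $w'$ have the same total weight, we may assume that $z\ge0$.

In each edge, mark the vertices with the largest values of $z$. The resulting load of every set $X_t=\{v:z_v>t\}$ is $\sum_ey(e)\phi(|e\cap X_t|)\le w(X_t)$. Integrating over $t\ge0$ gives a contradiction. ∎

*Proof of Proposition 4.5.* Let $G'$ be obtained from $G$ by deleting the edges of $F$. Set $V_c=\{v:(v,c)\notin F\}$ and $G_c=G'[V_c]$. The assumption on $\operatorname{disc}(F)$ gives
$$
\rho:=\frac{s\,e(G')}{\sum_c|V_c|}=1\pm O(1/n).
$$

*Step 1: dividing the edges among the colours.* Each $e\in G'$ lies in $G_c$ for $m_e=(1-O(\beta))m$ colours $c$. Moreover, $e(G_c\cap G_{c'})=(1-O(\beta))e(G)$ for all $c,c'$. The numbers
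$$
x_c=\sum_{e\in G_c}\frac1{m_e}-\frac{\rho|V_c|}{s}
$$
sum to zero and satisfy $|x_c|=O(\beta n)$. For $e\in G_c$, define
$$
y_c(e)=\frac1{m_e}+\sum_{c':\,e\in G_{c'}}\frac{x_{c'}-x_c}{m\cdot e(G_c\cap G_{c'})}.
$$
The correction terms are antisymmetric in $c$ and $c'$, and they sum to $-x_c$ over $e\in G_c$. Hence
$$
y_c(e)=\frac{1\pm O(\beta)}m,\qquad\sum_cy_c(e)=1,\qquad\sum_ey_c(e)=\frac{\rho|V_c|}s.\tag{7.1}
$$

*Step 2: markings.* Fix $c$, and set $y=(1-\beta)y_c$. For $v\in V_c$, let
$$
w_v=\rho-\beta\,\frac sk\sum_{e\ni v}y_c(e)=1\pm O(\beta).
$$
We check the assumptions of Lemma 7.2 for $G_c$. The total weights agree by (7.1). Let $X\subseteq V_c$. If $|X|\le n/2$, then spaciousness gives $\sum_{e\in G}\phi(|e\cap X|)\le(1-\varepsilon)m|X|$, and the required inequality follows.

Otherwise, $Y=V_c\setminus X$ has at most $n/2$ vertices, and the inequality is equivalent to
$$
\sum_{e\in G_c}y(e)\big(s-\phi(|e\setminus Y|)\big)\ge w(Y).
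$$
Spaciousness, applied to $V\setminus Y$, gives $\sum_{e\in G}(s-\phi(|e\setminus Y|))\ge(1+\varepsilon)m|Y|$. The summands lie in $[0,s]$ and vanish unless $e$ meets $Y$. Only $O(\beta m|Y|)$ edges of $G\setminus G_c$ meet $Y$, so the inequality holds in this case too.

Now mark each edge as in Lemma 7.2 with probability $1-\beta$, and uniformly at random otherwise. Under the weights $y_c$, every vertex of $V_c$ then has load $\rho$.

*Step 3: random walks.* Given the marking of an edge $e\in G_c$, order $e$ uniformly at random subject to the marked vertices occupying the heavy positions. For an ordering $g$ of $e$, let $\mu_c(g)$ be $y_c(e)$ times the probability of obtaining $g$.

The pattern of heavy positions has period $s$, so the tail and the head of this random arc have the same distribution. Thus, for every tuple $S$, the arcs with tail $S$ and the arcs with head $S$ have the same total weight. We denote it by $\pi_c(S)$.

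The front consists of $r$ heavy and $s-r$ light positions. So, given the marking, a vertex lies in the front with probability equal to its share. Hence the arcs whose front contains a given $v\in V_c$ have total weight $\rho$.

Let $\eta\gg1/t\gg1/n$. Give each walk $g_1,\dots,g_t$ in $G_c$ the colour $c$ and the weight
$$
\frac{\mu_c(g_1)}t\prod_{i=2}^t\frac{\mu_c(g_i)}{\pi_c(\text{tail of }g_i)} .
$$
For every $i$, the walks of colour $c$ with $g_i=g$ have total weight $\mu_c(g)/t$. Conditional on $g_i=g$, the rest of the walk is generated by Markov steps forwards and backwards.

Every arc of $G_c$ has weight between $\Omega(\beta/m)$ and $O(1/m)$. By (4.1), every tuple of $G_c$ lies in at least $(\varepsilon-2\beta)n^s$ edges of $G_c$. So all transition probabilities are $O_\beta(n^{-s})$. Consequently, conditional on $g_i=g$, the walk fails to be a path with probability $O_{\beta,t}(1/n)$. The same bound holds for the probability that it contains any given vertex outside $g$.

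*Step 4: the matching.* Let $\mathcal H$ be the hypergraph on the elements outside $F$ whose edges are the sets used by these coloured paths, with the weights above. It is $(t+st+\ell)$-uniform.

By (7.1), every edge of $G'$ has weighted degree $1-o(1)$ in $\mathcal H$. Every spot has weighted degree $1\pm O(1/t)$, since fronts contribute $\rho-o(1)$ and first tuples contribute $O(1/t)$.

All weighted pair degrees are $O_{\beta,t}(1/n)$, for the following reasons.

- Given two edges of $G'$, the second has a vertex outside the first, so Step 3 applies.
- For an edge $e$ and a spot of colour $c$, the weight is at most $y_c(e)$.
- For spots $(u,c)$ and $(v,c)$, the arcs containing both vertices have total $\mu_c$-weight $O(1/n)$. Step 3 applies to all other arcs containing $u$.
- Spots of different colours lie in no common edge of $\mathcal H$.

Rescale the weights by a factor $1-O(1/t)$ so that all weighted degrees are at most $1$. We apply Theorem 7.1 with $\xi=1/t$ to the following sets of paths. Their weights are stated up to a factor $1\pm O(1/t)$.

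- For $S\in\partial_\ell G$ and $i\in[t]$, the paths whose $i$th edge contains $S$. These have weight $\deg_{G'}(S)/t$.
- For $v\in V$, the paths that contain $v$. These have weight $|\{c:v\in V_c\}|$.
- For $c\in[m]$, the paths of colour $c$. These have weight $|V_c|/(st)$.

The resulting matching is a system. It covers all but an $O(1/t)$ proportion of the available edges at each $\ell$-set, of the available spots at each vertex and of the available spots of each colour. This gives (a).

Each colour has at most $n/t$ paths. The sets of the first kind with $i\in\{1,t\}$ show that every $\ell$-set underlies $O(n^s/t)$ end tuples. This gives (b). ∎

## §8. Conclusion

We have shown that, when $k-\ell$ does not divide $k$, robust connectivity and space leave only the trivial divisibility constraints as obstacles to a Hamilton $\ell$-decomposition. The assumption on $k-\ell$ is essential for our argument. If $k-\ell$ divides $k$, then the space condition reduces to exact regularity and Lemma 5.4 fails. Piga and Sanhueza-Matamala [17] showed that further modular obstructions do occur for $(k,\ell)=(3,2)$.

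Our results suggest three questions.

1. What is the best constant in Theorem 1.1(b) for even $\ell$? The construction in §3.3 is not regular in that case.
2. Can the error term in Theorem 1.3 be reduced to an additive constant? This would require an analysis of hosts in which some non-trivial sets have surplus close to zero.
3. For $\ell=1$, what is the exact degree from which every admissible regular $k$-graph has a decomposition? Corollary 3.3 reduces this to hosts with a sparse cut.
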